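\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\uQ}{\underline{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
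\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\title{Counting $2$-Selmer elements of elliptic curves with a $2$-isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Order by naive height the elliptic curves $E/\Q$ with a rational $2$-isogeny. The average size of their $2$-Selmer groups is infinite, because of the Tamagawa ratio $\TT(E)$. We show that $\#\Sel_2(E)-2\TT(E)$ has average exactly $6$. On the half of the family where $\TT(E)\le 1$, the $2$-Selmer group itself has average size $6$, in agreement with the Poonen--Rains model. The proof counts pairs of binary quadratic forms, using the equidistribution of a genus of forms for almost all discriminants.
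\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setup: Selmer groups of elliptic curves with an isogeny}
Write an elliptic curve $E/\Q$ as $y^2=x^3+Ax+B$, with integers $A,B$ such that $p^4\nmid A$ or $p^6\nmid B$ for every prime $p$. Its \emph{naive height} is $\max(4|A|^3,27B^2)$. Let $\EE_{m,\le H}$ be the set of isomorphism classes of pairs $(E,C)$, where $E$ has height at most $H$ and $C$ is the kernel of a rational cyclic $m$-isogeny.

The size of $\EE_{m,\le H}$ is now understood. Arango-Pi\~neros--Han--Padurariu--Park \cite{AHPP} treated the last level $m=5$, and Darda--Han \cite{DH} compared these counts with the stacky Batyrev--Manin conjecture. The next question is how the arithmetic of these curves differs from that of a general elliptic curve. The difference is most visible in the Selmer groups at primes dividing $m$.

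The basic case is $m=2$, where $\#\EE_{2,\le H}\asymp H^{1/2}$. Let $\phi\colon E\to E'$ be the isogeny and $\hat\phi$ its dual. The \emph{Tamagawa ratio}
\[
\TT(E)=\frac{\#\Sel_\phi(E)}{\#\Sel_{\hat\phi}(E')}
\]
is an explicit product of local factors, by Cassels \cite{Cassels}, and $\TT(E')=1/\TT(E)$.

Over all elliptic curves, $\#\Sel_2(E)$ has average $3$, by Bhargava--Shankar \cite{BS}. This agrees with the model of Poonen--Rains \cite{PR}. A marked rational point should double the average to $6$, and Bhargava--Ho \cite{BH} proved this for a general marked point. For a point of order two the prediction fails. Klagsbrun--Lemke Oliver \cite{KLO} showed that $\log\TT(E)$ is asymptotically normal with growing variance, so that $\#\Sel_2(E)$ has infinite average. Koymans--Smith \cite{KS} conjecture that Tamagawa ratios determine the order of magnitude of Selmer moments. They prove this when the torsion module is constant in the family, which is not the case here.

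\subsection{Results}
Our main theorem shows that the Tamagawa ratio accounts for the failure exactly, and recovers the constant $6$.

\begin{theorem}\label{thm:main}
As $H\to\infty$, we have
\[
\frac{1}{\#\EE_{2,\le H}}\sum_{(E,C)\in\EE_{2,\le H}}\bigl(\#\Sel_2(E)-2\TT(E)\bigr)\longrightarrow 6 .
\]
Furthermore, the pairs with $\TT(E)\le1$ have density $1/2$, and the average of $\#\Sel_2(E)$ over these pairs is $6$.
\end{theorem}

At least one of the two curves $E,E'$ has $\TT\le 1$. We prove a finer statement, which allows local conditions and separates the two stages of the descent. Put
\[
E_{a,b}\colon y^2=x(x^2+ax+b),\qquad c=a^2-4b,\qquad \ker\phi=\langle(0,0)\rangle .
\]

\begin{definition}
A \emph{large family} $\FF$ consists of a bounded Jordan measurable set $\Omega\subset\R^2$ of positive area, and nonempty compact open sets $\Sigma_p\subset\Z_p^2$ such that $\Sigma_p\supset\{(a,b):p^2\nmid bc\}$ for all large $p$. Let $\FF(X)$ be the set of $(a,b)\in\Z^2$ that lie in every $\Sigma_p$ and satisfy $bc\ne0$ and $(a/X,b/X^2)\in\Omega$. For an interval $J\subset\R$, let
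\[
\FF(X;J)=\Bigl\{(a,b)\in\FF(X):\frac{\log_2\TT(E_{a,b})}{\sqrt{2\log\log X}}\in J\Bigr\},
\]
and let $\gamma(J)$ be the standard Gaussian measure of $J$.
\end{definition}

\begin{theorem}\label{thm:general}
Let $\FF$ be a large family and put $V_\FF=\vol(\Omega)\prod_p\vol(\Sigma_p)$. For every interval $J$, as $X\to\infty$,
\begin{align}
\#\FF(X;J)&=\gamma(J)V_\FF X^3+o(X^3),\label{eq:zero}\\
\sum_{\FF(X;J)}\bigl(\#\Sel_\phi(E)-2\TT(E)\bigr)&=2\gamma(J)V_\FF X^3+o(X^3),\label{eq:first}\\
\sum_{\FF(X;J)}\bigl(\#\Sel_2(E)-\#\Sel_\phi(E)\bigr)&=4\gamma(J)V_\FF X^3+o(X^3).\label{eq:second}
\end{align}
\end{theorem}

Formula \eqref{eq:zero} is the theorem of \cite{KLO}, for a different ordering. The new statements are \eqref{eq:first} and \eqref{eq:second}. Table \ref{tab:known} compares Theorem \ref{thm:main} with earlier averages.

\begin{table}[ht]
\caption{Average size of $\Sel_n$ in families ordered by height.}\label{tab:known}
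\begin{tabular}{|l|c|c|l|}
\hline
Family & $n$ & Average & Reference\\ \hline
all curves & 2 & 3 & \cite{BS}\\ \hline
a marked point & 2 & 6 & \cite{BH}\\ \hline
a point of order $3$ & 2 & 3 & \cite{BH}\\ \hline
a point of order $2$ & 3 & 4 & \cite{BH}\\ \hline
a point of order $2$ & 2 & $\infty$ & \cite{KLO}\\ \hline
a point of order $2$, with $\TT\le1$ & 2 & 6 & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\end{table}

\begin{corollary}\label{cor:halves}
In any large family, the following hold.
\begin{enumerate}
\item Among the curves with $\TT(E)\le1$, at least one third have $\#\Sel_2(E)\le4$, and the average of $\#\Sha(E)[2]$ is at most $3$.
\item Among the curves with $\TT(E)\ge1$, a set of density one has $\#\Sel_2(E)=2\TT(E)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The average of $\#\Sel_\phi(E)$ has order $\sqrt{\log X}$; see \cite[Example 7.1]{KS}. Thus \eqref{eq:first} and \eqref{eq:second} determine the differences between three averages, each of which tends to infinity.
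\end{remark}

\begin{remark}[Limits of the method]
We obtain the first moment only, and not the distribution of $\Sel_2(E)$. The argument is special to $m=2$. It does not improve the bound on the average rank that follows from the $3$-Selmer average in \cite{BH}.
\end{remark}

\subsection{Sketch of the proof}
We parametrize $2$-Selmer elements by $\GL_2$-orbits of pairs $(Q_1,Q_2)$ of binary quadratic forms, and weight the orbits as in \cite{BS}. The usual sieve then breaks down. The centre of $\GL_2$ makes the number of integral orbits too large by a factor $\log X$, and the locally soluble orbits have density zero. Solubility imposes a condition at every prime dividing $b$, however large. The point is that, at almost all primes, this condition only says that each conic $z^2=Q_i$ is soluble. It therefore depends only on the genera of $Q_1$ and $Q_2$.

There are four steps.
\begin{enumerate}
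\item Section \ref{sec:param} expresses the summands in \eqref{eq:first} and \eqref{eq:second} as weighted counts of orbits.
\item Section \ref{sec:conics} counts single forms with soluble conic, by Siegel's mass formula.
\item Section \ref{sec:analytic} proves the \emph{main analytic lemma}. It implies that $Q_1$ and $Q_2$ may be counted independently, with a power-saving error, whatever their genera.
\item Section \ref{sec:proof} combines these results and computes the constants.
\end{enumerate}

The parametrization is a form of the classical second descent by a $2$-isogeny. Oller \cite{Oller} used its analogue for $\GL_{2n}$, $n\ge2$, to bound isogeny Selmer groups in higher genus. The main analytic lemma is an averaged substitute for Duke's theorem \cite{Duke}. Its proof uses Linnik's idea of moving a form along a split prime; compare \cite{EMV}. Siegel's formula is used to count isotropic ternary forms in \cite{GGSW}.

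Throughout, $\omega(n)$ is the number of primes dividing $n$, and $\eps>0$ is arbitrary. Implied constants may depend on $\eps$, on $\FF$, and on fixed test functions.

\section{Parametrizing Selmer elements by pairs of quadratic forms}\label{sec:param}

\subsection{Two weighted counts}
Let $E=E_{a,b}$ be defined over a field $k$ of characteristic zero, and let $L=k[\theta]/(\theta^2+a\theta+b)$. We recall the standard description of $2$-descent. We have $E[2]\cong\Res_{L/k}\mu_2$, so $H^1(k,E[2])=L^\times/L^{\times2}$. The Kummer map sends $(x,y)$ to $x-\theta$ whenever this is a unit of $L$. The sequence $0\to E[\phi]\to E[2]\to E'[\hat\phi]\to0$ gives the exact sequence
\begin{equation}\label{eq:exact}
k^\times/k^{\times2}\longrightarrow L^\times/L^{\times2}\xrightarrow{\ \Nm\ }k^\times/k^{\times2}.
\end{equation}
For $k=\Q_v$, let $K_v$ be the Kummer image and $U_v$ its preimage in $\Q_v^\times/\Q_v^{\times2}$. The local conditions defining $\Sel_\phi(E)$, $\Sel_2(E)$ and $\Sel_{\hat\phi}(E')$ are $U_v$, $K_v$ and $\Nm K_v$. We have
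\begin{equation}\label{eq:local}
\frac{\#K_v}{\#E(\Q_v)[2]}=|2|_v^{-1},\qquad \TT(E)=\prod_v\frac{\#U_v}{2},
\end{equation}
the second identity being Cassels' formula. If $p$ is odd and $p^2\nmid bc$, the factor of $\TT(E)$ at $p$ is $2$ when $p\mid c$, is $1/2$ when $p\mid b$, and is $1$ otherwise \cite[\S\S3--4]{KLO}.

Now let $k=\Q$. Call $(a,b)$ \emph{generic} if neither $b$ nor $c$ is a square. Call $\beta\in L^\times/L^{\times2}$ \emph{irreducible} if $\Nm\beta\notin\{1,b\}$ modulo squares. Put
\[
S(a,b)=\#\Sel_2(E)-\#\Sel_\phi(E),\qquad \bar S(a,b)=\tfrac12\#\Sel_\phi(E)-\TT(E).
\]
We give each $\Z_p^\times$ its Haar probability measure.

\begin{lemma}\label{lem:weights}
If $(a,b)$ is generic, then
\[
S(a,b)=\sum_{\beta}\prod_v\one_{K_v}(\beta),\qquad
\bar S(a,b)=\sum_{\beta}\one_{K_\infty}(\beta)\prod_p\int_{\Z_p^\times}\one_{K_p}(\delta\beta)\dd\delta ,
\]
where $\beta$ runs over the irreducible classes.
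\end{lemma}

\begin{proof}
The first map in \eqref{eq:exact} has kernel $\{1,c\}$. So exactly $\#\Sel_\phi(E)/2$ elements of $\Sel_2(E)$ have norm $1$. Multiplying by the class $-\theta$ of $(0,0)$ shows that equally many have norm $b$. This proves the first formula.

Only classes with norm in $\Sel_{\hat\phi}(E')$ contribute to the second sum. Fix $x\in\Sel_{\hat\phi}(E')$. By the Hasse norm theorem, $x=\Nm\beta_0$ for some $\beta_0$. The classes of norm $x$ are the $\delta\beta_0$ with $\delta\in\Q^\times/\Q^{\times2}$, each occurring twice. At each place, the set of $\delta$ with $\delta\beta_0\in K_v$ is a coset of $U_v$, and it is the group of unit classes for almost all $v$.

The restricted product of the groups $\Q_v^\times/\Q_v^{\times2}$ is the direct product of $\Q^\times/\Q^{\times2}$ and $\prod_p\Z_p^\times/\Z_p^{\times2}$. Summing over the first factor and integrating over the second therefore computes the volume of the product of these cosets. This volume is
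\[
\#U_\infty\cdot\frac{\#U_2}{4}\prod_{p>2}\frac{\#U_p}{2}=\TT(E).
\]
So each $x\ne1,b$ contributes $\TT(E)/2$. The total is $\frac12\TT(E)(\#\Sel_{\hat\phi}(E')-2)=\bar S(a,b)$.
\end{proof}

\subsection{Rational orbits}
Let $W$ be the space of forms $Q=q_0r^2+2q_1rs+q_2s^2$, with coordinates $q_0,q_1,q_2$. Put
\[
d(Q)=q_1^2-q_0q_2,\qquad \langle Q,Q'\rangle=q_0q_2'-2q_1q_1'+q_2q_0' .
\]
Write $Qg$ for the composite of $Q$ with $g\in\GL_2$. Let $\GL_2$ act on pairs $\uQ=(Q_1,Q_2)\in V=W\oplus W$ by
\[
\uQ g=\bigl(Q_1g,\ \det(g)^{-2}\,Q_2g\bigr).
\]
With $d_i=d(Q_i)$, the functions $a=\langle Q_1,Q_2\rangle$ and $b=d_1d_2$ are invariant. The invariant $c=a^2-4b$ is the resultant of $Q_1$ and $Q_2$. It is also the discriminant of the binary form $d(xQ_1+yQ_2)$.

Given $\beta\in L^\times$ and a basis $e_1,e_2$ of $L$, define a pair $\uQ$ by
\begin{equation}\label{eq:pair}
\beta\,(re_1+se_2)^2=d(Q_1)\,Q_2(r,s)-\theta\,Q_1(r,s).
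\end{equation}
For $\beta=1$ and the basis $1,\theta$, this gives $\uQ_{a,b}=(-2rs+as^2,\ r^2-bs^2)$.

\begin{lemma}\label{lem:orbits}
Suppose that $bc\ne0$.
\begin{enumerate}
\item Formula \eqref{eq:pair} gives a bijection from $L^\times/L^{\times2}$ to the set of $\GL_2(k)$-orbits with invariants $(a,b)$. The stabilizers are isomorphic to $E(k)[2]$, and $d_1\equiv\Nm\beta$ modulo squares. For $\delta\in k^\times$, the class $\delta\beta$ corresponds to $(\delta Q_1,\delta^{-1}Q_2)$.
\item If $k=\Q_v$, then $\beta\in K_v$ if and only if the genus one curve
\begin{equation}\label{eq:curve}
z_1^2=Q_1(r,s),\qquad z_2^2=Q_2(r,s)
\end{equation}
has a $\Q_v$-point. We then call $\uQ$ \emph{soluble}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $bc\ne0$, over $\bar k$ any pair is equivalent to $(r^2+s^2,\ \alpha r^2+\alpha's^2)$, with $\alpha+\alpha'=a$ and $\alpha\alpha'=b$. So there is one geometric orbit, and its stabilizer has order $4$. A change of basis in \eqref{eq:pair} acts through the given action of $\GL_2$. Hence the stabilizer of $\uQ_{a,b}$ is $\Res_{L/k}\mu_2$, and the pair attached to $\beta$ is its translate by multiplication by $\sqrt\beta$. The bijection follows from $H^1(k,\GL_2)=1$. The last two claims follow from this description and \eqref{eq:pair}.

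(2) Every class in $K_v$ is $x-\theta$ for some point with $y\ne0$. Taking $e_1=1$ gives $Q_1(1,0)=1$ and $Q_2(1,0)=x/d_1$. The latter is a square, since $x\Nm(x-\theta)=y^2$. Conversely, a point of \eqref{eq:curve} can be moved so that $z_1z_2\ne0$ and $re_1+se_2$ is a unit. Put $x=d_1z_2^2/z_1^2$. Then $\beta\equiv x-\theta$, and $x\Nm(x-\theta)$ is a square.
\end{proof}

In particular, $\beta$ is irreducible exactly when neither $d_1$ nor $d_2$ is a square. We then call $\uQ$ irreducible too.

\subsection{Integral orbits}
For $Q\in W(\Q_v)$ with $d(Q)\ne0$, put $\kappa_v(Q)=1$ if the conic $z^2=Q(r,s)$ has a $\Q_v$-point, and $\kappa_v(Q)=-1$ otherwise. This is the Hilbert symbol of $d(Q)$ with any nonzero value of $Q$, so
\begin{equation}\label{eq:kappa}
\kappa_v(\delta Q)=(\delta,d(Q))_v\,\kappa_v(Q).
\end{equation}

\begin{lemma}\label{lem:integral}
Let $a,b\in\Z_p$ with $bc\ne0$. If $p=2$, assume that $16\mid a$ and $256\mid b$. Then every soluble orbit with invariants $(a,b)$ meets $V(\Z_p)$.
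\end{lemma}

\begin{proof}
Let $\beta=x-\theta$ come from a point with $y\ne0$. If $x\notin\Z_p$, then $1-\theta/x$ is a square by the binomial series. So is $x$, because $y^2=x^3\Nm(1-\theta/x)$. Thus $\beta$ is trivial, and we take $\uQ_{a,b}$.

Let $x\in\Z_p$. If $\ord_px>\ord_pb$, the equation of $E$ shows that these valuations have the same parity. So in all cases $x=Dm^2$ with $D,m\in\Z_p$ and $D\mid b$. Put $n=y/(Dm)$, so that $n^2=Dm^4+am^2+b/D$. The pair
\[
\bigl(r^2-Ds^2,\ \ m^2r^2+2nrs+(a+Dm^2)s^2\bigr)
\]
is integral and has invariants $(a,b)$. Evaluating \eqref{eq:pair} at $(1,0)$ shows that its class is $x-\theta$.
\end{proof}

When $bc\neq0$, let $m_p(\uQ)$ be the number of $g\in\GL_2(\Q_p)/\GL_2(\Z_p)$ with $\uQ g$ integral. The action is proper on the locus $bc\ne0$, so $m_p$ is finite and locally constant there.

\begin{lemma}\label{lem:good}
Let $p$ be odd, and let $\uQ\in V(\Z_p)$ have $bc\ne0$.
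\begin{enumerate}
\item At most $1+\frac12\ord_pc$ of the cosets counted by $m_p(\uQ)$ satisfy $p^2\nmid d(Q_1g)$.
\item If $p^2\nmid bc$, then $m_p(\uQ)=1$, and $\uQ$ is soluble if and only if $\kappa_p(Q_1)=\kappa_p(Q_2)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a coset is a maximal lattice for $Q_1$. If $Q_1$ is anisotropic, there is only one. Otherwise we may assume that $Q_1=2rs$, and the maximal lattices correspond to $\diag(p^j,p^{-j})$ with $j\in\Z$. If $Q_2$ has coordinates $q_0,q_1,q_2$, then $c=4q_0q_2$. Both $p^{2j}q_0$ and $p^{-2j}q_2$ must be integral, and the bound follows.

(2) The first claim follows from (1), and the condition on $\kappa_p$ is clearly necessary. For the converse, it suffices to find a smooth $\F_p$-point on \eqref{eq:curve}. If $p\nmid bc$, the reduction is a smooth genus one curve, and has a point.

If $p\parallel c$, the reductions of $Q_1,Q_2$ are nondegenerate, not proportional, and have a common factor, say $r$. Setting $r=1$ and eliminating $s$ leaves a smooth affine conic $z_2^2=\alpha z_1^2+\alpha'$ with $\alpha\alpha'\neq0$. It has a point.

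If $p\parallel b$, say $p\mid d_1$, then $\kappa_p(Q_1)=1$ means that $Q_1\equiv r^2$ in suitable coordinates. The smooth conic $z_2^2=Q_2$ has $p+1$ points, at most two of them with $r=0$. Take any other point, and put $z_1=r$.
\end{proof}

\subsection{Geometric interpretation}
By Lemma \ref{lem:orbits}, the quotient of $\{bc\ne0\}\subset V$ by $\GL_2$ and by scaling is the classifying stack of $E[2]$ over the moduli stack $\mathcal{Y}_0(2)$. Above the cusp $b=0$ there are two boundary divisors, $d_1=0$ and $d_2=0$. Summing over the relative sizes of $d_1$ and $d_2$ produces a factor $\log X$. The solubility of each conic costs a factor $(\log X)^{-1/2}$. This is why $S$ has a finite, nonzero average.

\section{Counting soluble conics}\label{sec:conics}

\subsection{Siegel's formula}
Let $d$ be a nonsquare integer and $\chi_d=\bigl(\frac{4d}{\cdot}\bigr)$. Let $W_d$ be the quadric $d(Q)=d$. It carries the measures $\mu_{d,v}$ obtained by dividing $\dd q_0\dd q_1\dd q_2$ by the differential of $d(Q)$. Put $\mu_d=\prod_v\mu_{d,v}$ and $\kappa=\prod_v\kappa_v$ on $W_d(\A)$. Products over primes are taken in increasing order.

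Give $[\SL_2]=\SL_2(\Q)\backslash\SL_2(\A)$ its invariant probability measure. For a function $\Phi$ on $W_d(\A)$, put
\[
\Theta_d(g;\Phi)=\sum_{Q\in W_d(\Q)}\Phi(Qg).
\]
Suppose that $\Phi=\prod_v\Phi_v$ is bounded, measurable and compactly supported, with $\Phi_p=\one_{W(\Z_p)}$ for almost all $p$. Siegel's mass formula states that
\begin{equation}\label{eq:siegel}
\int_{[\SL_2]}\Theta_d(g;\Phi)\dd g=\int_{W_d(\A)}\Phi\cdot(1+\kappa)\dd\mu_d ;
\end{equation}
see \cite{Weil,BR}. Indeed, $\SL_2$ has Tamagawa number $1$, and the stabilizer $\mathrm{SO}(Q)$ has Tamagawa number $2$. So each rational orbit contributes twice the integral of $\Phi$ over its adelic orbit. By the Hasse norm theorem and Hilbert reciprocity, these adelic orbits partition the set $\kappa=1$.

We record the local densities. Let $p$ be odd. Counting smooth points modulo $p$ shows that $W_d(\Z_p)$ has measure $1+\chi_d(p)/p$ if $p\nmid d$, and measure $1-p^{-2}$ if $p\parallel d$. In general, separating the content of $Q$ bounds the measure by $(1+1/p)\sum_{j\ge0}p^{-j}\le2$. In the same way, $W_d(\Z_2)$ has measure $O(1)$. At infinity, the set where $|Q|=\max|q_i|\le Y$ has measure $O(Y)$.

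For odd $p$, define functions on $W(\Z_p)$ by
\[
w_p=\one_{\kappa_p=1},\qquad \bar w_p(Q)=\int_{\Z_p^\times}w_p(\delta Q)\dd\delta .
\]
By \eqref{eq:kappa}, $\bar w_p=1/2$ if $\ord_pd$ is odd, and $\bar w_p=w_p$ otherwise. The map $(q_0,q_1,q_2)\mapsto(\delta q_0,q_1,\delta^{-1}q_2)$ preserves $\mu_{d,p}$ and multiplies $\kappa_p$ by $(\delta,d)_p$. Hence $w_p$ and $\bar w_p$ have the same integral over $W_d(\Z_p)$, and
\begin{equation}\label{eq:vanish}
\int \bar w_p\,\kappa_p\dd\mu_{d,p}=0\qquad\text{if }\ord_pd\text{ is odd}.
\end{equation}
Let $\sigma_p(d)=\one_{p^2\nmid d}\int w_p\dd\mu_{d,p}$. Thus $\sigma_p(d)$ is $1+\chi_d(p)/p$, or $\frac12(1-p^{-2})$, or $0$, according as $\ord_pd$ is $0$, $1$, or larger.

Let $\varrho$ be the even multiplicative function with $\varrho(p)=1/2$ and $\varrho(p^j)=2$ for $j\ge2$. The computations above give
\begin{equation}\label{eq:densitybound}
\int w_p\dd\mu_{d,p}\le\varrho(p^{\ord_pd})\bigl(1-\chi_d(p)/p\bigr)^{-1}.
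\end{equation}

\subsection{Averaging over the discriminant}
Sums marked $\sum'$ are restricted to nonsquares. The main result of this section is the following.

\begin{theorem}\label{thm:conics}
Fix $R\ge2$ and an interval $J$. Fix a Riemann integrable function $F_\infty$ of compact support on $\R$, and a locally constant function $F$ of compact support on $\prod_{p\le R}(\Z_p\setminus\{0\})$. As $D\to\infty$,
\[
\sideset{}{'}\sum_{d}F_\infty(d/D)F(d)\prod_{p>R}\sigma_p(d)
=\Bigl(\gamma(J)\,C_R\int F_\infty\int F+o(1)\Bigr)\frac{D}{\sqrt{\pi\log D}} .
\]
Here the sum is over $d$ with $(\omega(d)-\frac12\log\log D)/(\frac12\log\log D)^{1/2}\in J$, and
\[
C_R=\prod_{p\le R}(1-1/p)^{-1/2}\prod_{p>R}\Bigl((1-1/p)^{-1/2}\int_{\Z_p}\sigma_p\Bigr).
\]
\end{theorem}

We use two standard consequences of the Selberg--Delange method and Siegel's theorem; see \cite[Chapters II.5, II.6, II.8]{Ten} and \cite{FI}. First, $\sum_{d\le D}\varrho(d)\asymp D/\sqrt{\log D}$. Second, $\sum_{d\le D}\varrho(d)\chi(d)\ll_A D(\log D)^{-A}$ for nonprincipal $\chi$ of modulus at most $(\log D)^A$.

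\begin{lemma}\label{lem:L}
Let $L_y(d)=\prod_{p\le y}(1-\chi_d(p)/p)^{-1}$. For $y\ge1$,
\[
\limsup_{D\to\infty}\frac{\sqrt{\log D}}{D}\sideset{}{'}\sum_{|d|\le D}\varrho(d)\,\bigl|L(1,\chi_d)-L_y(d)\bigr|^2\ll y^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $N=(\log D)^8$ and $t(d)=\sum_{n>N}\chi_d(n)/n$. By P\'olya--Vinogradov, the terms with $n>D^{2/3}$ contribute $O(D^{-1/7})$ to $t(d)$. Square the remaining sum, and sum over all $|d|\le D$. The pairs $n,n'$ with $nn'$ a square contribute $O(DN^{-1/2})$. The other pairs contribute $O(D^{2/3}\log D)$, by P\'olya--Vinogradov in $d$. Hence $\sum'|t(d)|^2\ll D(\log D)^{-4}$. Since $t(d)\ll\log D$ and $\sum\varrho(d)^2\ll D$, Cauchy--Schwarz gives $\sum'\varrho(d)|t(d)|^2\ll D/\log D$.

The terms with $n>N$ in the Dirichlet series for $L_y(d)$ contribute $o(1)$, uniformly in $d$. What remains is the sum of $\chi_d(n)/n$ over odd $n\le N$ with a prime factor larger than $y$. Expand its square, and sum over all $d\neq0$ with weight $\varrho(d)$. The terms with $nn'$ not a square are negligible, by the second estimate above. The others contribute
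$\ll D(\log D)^{-1/2}\sum_{m>y}m^{-2+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conics}]
Fix $y>R$. For $p>y$ with $p\nmid d$, replace $\sigma_p(d)$ by $1-p^{-2}$. This multiplies the summand by $L_y(d)/L(1,\chi_d)$, and so changes it by $O_R(\varrho(d)|L(1,\chi_d)-L_y(d)|)$. By Lemma \ref{lem:L}, the sum changes by $O_R(y^{-1/4}D/\sqrt{\log D})$ for large $D$.

Now fix the sign of $d$ and its part supported on the primes up to $y$; there are finitely many choices. The new arithmetic weight is a periodic function of the cofactor $n$, times $\mu^2(n)2^{-\omega(n)}$. In a fixed reduced residue class, the Selberg--Delange method gives
\[
\sum_{n\le D}\mu^2(n)(u/2)^{\omega(n)}=\bigl(C(u)+o(1)\bigr)D(\log D)^{u/2-1},
\]
uniformly for complex $u$ near $1$, with $C(u)$ continuous and independent of the class. Taking $u=1$, we find that the weight has mean value asymptotic to $(\log D)^{-1/2}/\Gamma(1/2)$ times the product of its local means, each multiplied by $(1-1/p)^{-1/2}$. Taking $u=\exp(it/(\frac12\log\log D)^{1/2})$ gives the normal law for $\omega(d)$, by L\'evy's continuity theorem. Approximate $F_\infty$ by step functions, and let $y\to\infty$.
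\end{proof}

We also need a uniform upper bound. For $D_1,D_2\ge2$, give the integer pairs with $0<|d_i|\le D_i$ the probability measure proportional to $\varrho(d_1)\varrho(d_2)$. Write $\mathbf{P}$ and $\mathbf{E}$ for probability and expectation.

\begin{lemma}\label{lem:upper}
Uniformly in $D_1,D_2$, we have $\mathbf{P}(k_1\mid d_1,\ k_2\mid d_2)\ll(k_1k_2)^{-1+\eps}$. For any function $h\ge0$,
\[
\sideset{}{'}\sum_{|d_i|\le D_i}h(d_1,d_2)\prod_{i=1}^2\varrho(d_i)L(1,\chi_{d_i})\ll\frac{D_1D_2}{\sqrt{\log D_1\log D_2}}\,(\mathbf{E}h^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\varrho(kn)\le4^{\omega(k)}\varrho(n)$ and from $\log 2D\ll\log(2k)\log(2D/k)$ for $k\le D$. The second follows from Cauchy--Schwarz and Lemma \ref{lem:L} with $y=1$.
\end{proof}

\section{Equidistribution of genera for almost all discriminants}\label{sec:analytic}

\subsection{Setup}
\begin{definition}
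Let $Y\ge1$, and let $n$ be a positive integer. A measurable function $\Phi$ on $W_d(\A)$ is \emph{$(Y,n)$-admissible} if:
\begin{enumerate}
\item $|\Phi|\le1$, and $\Phi$ is supported on $\{|Q_\infty|\le Y\}\times W(\widehat\Z)$;
\item for each $p\nmid2nd$, it is the product of $\one_{W(\Z_p)}$ and a function of the other components.
\end{enumerate}
\end{definition}

There is no condition at the primes dividing $d$, so $\Phi$ may select a single genus.

By reduction theory, each point of $[\SL_2]$ has a representative $g$ with finite part in $\SL_2(\widehat\Z)$ and with $g_\infty\in\diag(y^{1/2},y^{-1/2})\,\mathcal{C}$. Here $y\ge1$, and $\mathcal{C}$ is a fixed compact set. The points with $y>P$ have measure $O(1/P)$. If $\Phi$ is admissible, the forms contributing to $\Theta_d(g;\Phi)$ are integral and lie in a box
\begin{equation}\label{eq:box}
|q_0|\le CY/y,\qquad|q_1|\le CY,\qquad|q_2|\le CYy,
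\end{equation}
with $C\geq1$ absolute. Also $|d|\le2Y^2$. Since $q_0q_2=q_1^2-d\ne0$, the divisor bound gives
\begin{equation}\label{eq:sup}
\Theta_d(g;\Phi)\ll Y^{1+\eps},
\end{equation}
uniformly in $g$ and in the nonsquare $d$.

Let $\mathcal{H}_p$ be the set of $p(p+1)$ cosets $h\SL_2(\Z_p)$ in $\SL_2(\Z_p)\diag(p,p^{-1})\SL_2(\Z_p)$. If $f\in L^2([\SL_2])$ is right invariant under $\SL_2(\Z_p)$, let $T_pf(g)$ be the average of $f(gh)$ over $\mathcal{H}_p$. The Gelbart--Jacquet bound towards the Ramanujan conjecture \cite{GJ,COU} shows that $T_p$ has norm $O(p^{-1/2+\eps})$ on functions of mean zero. We use it in the form
\begin{equation}\label{eq:gap}
\|T_pf\|_2\ll p^{-1/3}\|f\|_2\qquad\text{if }\textstyle\int f=0,
\end{equation}
with an absolute constant.

\subsection{The main analytic lemma}

\begin{lemma}[Main analytic lemma]\label{lem:main}
Let $n\le Y^2$. For each nonsquare $d$, let $\Phi_d$ be $(Y,n)$-admissible. Let $f$ be a bounded function of mean zero on $[\SL_2]$, right invariant under $\SL_2(\Z_p)$ for all $p\nmid2n$. Then
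\[
\sideset{}{'}\sum_d\Bigl|\int_{[\SL_2]}\Theta_d(g;\Phi_d)f(g)\dd g\Bigr|\ll\|f\|_\infty\,Y^{3-1/18},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
By \eqref{eq:sup}, we may assume that $Y$ is large. Normalize so that $\|f\|_\infty=1$. After multiplying each $\Phi_d$ by a number of modulus one, the left side is $\Lambda(f)$, where
\[
\Lambda(Z)=\int_{[\SL_2]}\sideset{}{'}\sum_d\sum_{Q\in W_d(\Q)}\Phi_d(Qg)\,Z(Q,g)\dd g .
\]
Put $P=Y^{1/6}$, and let $\mathcal{P}$ be the set of primes in $(P,2P]$ not dividing $2n$. Then $\#\mathcal{P}\gg P/\log P$.

\emph{Step 1: moving along a split prime.} Let $p\in\mathcal{P}$, and suppose that $Qg_p$ is integral. Let $\mathcal{H}_p(Q,g)$ be empty if $p\mid d(Q)$. Otherwise let it be the set of $h\in\mathcal{H}_p$ for which $Qg_ph$ is integral. It has at most two elements, by the description of maximal lattices in the proof of Lemma \ref{lem:good}. Define
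\[
Z_p(Q,g)=f(g)+\sum_{h\in\mathcal{H}_p(Q,g)}\bigl(f(gh)-f(g)\bigr),
\]
so that $|Z_p|\le5$. We claim that $\Lambda(Z_p)=\Lambda(f)$. Write the sum over $h$ as an integral over the double coset. The involution $(g,h)\mapsto(gh,h^{-1})$ preserves the measure. For $p\nmid d$, admissibility shows that it also preserves the weight $\Phi_d(Qg)\one_{W(\Z_p)}(Qg_ph)$. It changes the sign of $f(gh)-f(g)$, and the claim follows. Hence $\Lambda(f)=\Lambda(Z)$, where $Z$ is the average of the $Z_p$ over $\mathcal{P}$.

\emph{Step 2: discarding the weights.} By \eqref{eq:sup}, the region $y>P$ contributes $O(Y^{3+\eps}/P)$ to $\Lambda(Z)$. For $y\le P$, the box \eqref{eq:box} contains $\asymp Y^3$ integral forms. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\Lambda(Z)\ll \frac{Y^{3+\eps}}{P}+Y^3\Bigl(\int_{y\le P}\operatorname*{avg}_{Q}|Z(Q,g)|^2\dd g\Bigr)^{1/2},
\end{equation}
where the average is over all integral forms in the box. The functions $\Phi_d$ no longer appear.

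\emph{Step 3: averaging over all forms.} Fix $g$ and $h\in\mathcal{H}_p$. After a change of variables in $\SL_2(\Z_p)$, the condition $h\in\mathcal{H}_p(Q,g)$ says that $p^2\mid q_2$ and $p\nmid q_1$. It depends only on $Q$ modulo $p^2$, and has density $(p-1)/p^3$. So the mean of $Z_p(Q,g)$ over $Q$ modulo $p^2$ is
\[
z_p(g)=p^{-2}f(g)+(1-p^{-2})T_pf(g).
\]
By \eqref{eq:gap}, $\|z_p\|_2\ll P^{-1/3}$. The sides of the box have length at least $Y/P=P^5$. For $p\ne p'$, the Chinese remainder theorem therefore gives
\[
\operatorname*{avg}_QZ_p\overline{Z_{p'}}=z_p\overline{z_{p'}}+O(1/P).
\]
Thus the integral in \eqref{eq:CS} is $\ll(\#\mathcal{P})^{-1}+P^{-2/3}+P^{-1}\ll P^{-2/3}$. We conclude that $\Lambda(f)\ll Y^3P^{-1/3}$.
\end{proof}

We apply the lemma to pairs of forms. Let $\Psi$ be a step function on $V(\R)$, that is, a finite linear combination of indicator functions of bounded boxes. Let $\psi\colon V(\Z/n)\to[0,1]$. For each $p$, let $\varpi_p\colon W(\Z_p)\to[0,1]$ be measurable, invariant under $\SL_2(\Z_p)$, and equal to $1$ where $p\nmid d$. For $Y=(Y_1,Y_2)$ with $Y_1Y_2=X$, define a function on $V(\R)\times V(\widehat\Z)$, extended by zero to $V(\A)$, by
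\begin{equation}\label{eq:test}
\Phi(Q_1,Q_2)=\Psi(Q_1/Y_1,Q_2/Y_2)\,\psi(Q_1,Q_2)\prod_p\varpi_p(Q_1)\varpi_p(Q_2).
\end{equation}
For nonsquares $d_1,d_2$, the count and its expected value are
\begin{align*}
N_Y(d_1,d_2)&=\int_{[\SL_2]}\sum_{Q_i\in W_{d_i}(\Q)}\Phi(Q_1g,Q_2g)\dd g,\\
M_Y(d_1,d_2)&=\iint\Phi(Q_1,Q_2)\,(1+\kappa(Q_1))(1+\kappa(Q_2))\dd\mu_{d_1}\dd\mu_{d_2}.
\end{align*}
Both vanish unless $|d_i|\ll Y_i^2$. In particular, they vanish unless $Y_1,Y_2\gg1$.

\begin{corollary}\label{cor:indep}
Uniformly in $Y$, $\psi$, $(\varpi_p)$ and $n\le X$,
\[
\sideset{}{'}\sum_{d_1,d_2}\bigl|N_Y(d_1,d_2)-M_Y(d_1,d_2)\bigr|\ll_\Psi n^6X^{3-1/40}.
\]
\end{corollary}

\begin{proof}
By symmetry, assume that $Y_2\ge X^{1/2}$. Splitting into boxes and residue classes writes $\Phi$ as a combination, with bounded coefficients, of $O(n^6)$ products $\Phi_1(Q_1)\Phi_2(Q_2)$. Here $\Phi_i$ is $(C_\Psi Y_i,n)$-admissible for a constant $C_\Psi\geq1$. For one such product, \eqref{eq:siegel} gives
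\[
N_Y-M_Y=\int\Theta_{d_2}(g;\Phi_2)f(g)\dd g,\qquad f=\Theta_{d_1}(\,\cdot\,;\Phi_1)-\int\Theta_{d_1}(\,\cdot\,;\Phi_1).
\]
By \eqref{eq:sup}, $\|f\|_\infty\ll Y_1^{1+\eps}$. Apply Lemma \ref{lem:main} for each of the $O(Y_1^2)$ values of $d_1$. The total is $\ll X^{3+\eps}Y_2^{-1/18}\ll X^{3-1/40}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}

We prove \eqref{eq:second} and \eqref{eq:first} together. In the \emph{soluble case} we sum $S(a,b)$ and put $\tau=4$. In the \emph{averaged case} we sum $\bar S(a,b)$ and put $\tau=1$. In both cases we must show that the sum over $\FF(X;J)$ is $\tau\gamma(J)V_\FF X^3+o(X^3)$. Replacing $(a,b)$ by $(16a,256b)$, we may assume that Lemma \ref{lem:integral} applies throughout $\Sigma_2$.

\subsection{The weights}
Give $\GL_2(\Z_p)$ volume $1$. Write elements of $\GL_2^+(\R)$ as $t^{1/2}g_0$ with $g_0\in\SL_2(\R)$. Use the Haar measure on $\GL_2(\R)$ that restricts to $\dd g_0\dd t/t$, where $\SL_2(\Z)\backslash\SL_2(\R)$ has volume $1$. The \emph{orbital integral} of a function $\lambda_v$ on $V(\Q_v)$ at $\uQ$ is $\int_{\GL_2(\Q_v)}\lambda_v(\uQ g)\dd g$.

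In the soluble case, let $\lambda_p=1/m_p$ on the soluble pairs in $V(\Z_p)$ with invariants in $\Sigma_p$, and let $\lambda_p=0$ elsewhere. In the averaged case, replace this function by $\int_{\Z_p^\times}\lambda_p(\delta Q_1,\delta^{-1}Q_2)\dd\delta$, and read $\bar w_p$ for $w_p$ in what follows. By Lemmas \ref{lem:orbits} and \ref{lem:integral}, the orbital integral of $\lambda_p$ is $\one_{\Sigma_p}$ times the factor at $p$ in Lemma \ref{lem:weights}.

Let $p$ be odd. By Lemma \ref{lem:good} and \eqref{eq:kappa}, on $V(\Z_p)$ we have
\begin{align}
\lambda_p(\uQ)&=w_p(Q_1)w_p(Q_2)&&\text{if $p$ is large and $p^2\nmid bc$},\label{eq:product}\\
\lambda_p(\uQ)&\le 2^{\one[p\mid\gcd(d_1,d_2)]}\,w_p(Q_1)w_p(Q_2)&&\text{always}.\label{eq:major}
\end{align}

Every real orbit with $bc\ne0$ and invariants in $\Omega$ meets a fixed compact set. Indeed, for $c<0$ the only orbit is that of $\uQ_{a,b}$. For $c>0$ we can take $Q_1=\pm r^2\pm s^2$ and $Q_2$ diagonal, with entries equal up to sign to the roots of $x^2-ax+b$. So there is a continuous function $\Psi_0\ge0$ of compact support whose orbital integral is at least $1$ on all these orbits. On the soluble pairs with invariants in $\Omega$, let $\lambda_\infty$ be $\Psi_0$ divided by its orbital integral. Let $\lambda_\infty=0$ elsewhere. This function is bounded, compactly supported and Riemann integrable.

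For a $\GL_2(\Z)$-invariant set $\mathcal{S}$ of irreducible pairs in $V(\Z)$, put
\begin{equation}\label{eq:nu}
\nu(\mathcal{S})=2\int_{\GL_2(\Z)\backslash\GL_2(\R)}\sum_{\uQ\in\mathcal{S}}\lambda_\infty(X^{-1/2}\uQ g)\prod_p\lambda_p(\uQ)\dd g .
\end{equation}
Since $\GL_2$ has class number one, unfolding shows that the mass of a rational orbit is $2/\#E(\Q)[2]$ times the product of its orbital integrals. So the pairs above a generic $(a,b)\in\FF(X)$ have mass $S(a,b)$ in the soluble case and $\bar S(a,b)$ in the averaged case.

There are $O(X^2)$ nongeneric $(a,b)$. They are negligible, because $H^1(\Q,E[2])$ has only $O(4^{\omega(2bc)})=O(X^\eps)$ classes unramified outside $2bc$.

Finally, put $Y_1=X^{1/2}/t$ and $Y_2=X^{1/2}t$. For weights of the form \eqref{eq:test}, with $\psi$ invariant under $\SL_2$, the total mass in \eqref{eq:nu} becomes
\begin{equation}\label{eq:Yint}
2\int_0^\infty\sideset{}{'}\sum_{d_1,d_2}N_Y(d_1,d_2)\,\frac{\dd Y_1}{Y_1}.
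\end{equation}

\subsection{Removing large square factors}
Fix large integers $R$ and $k$. Call $(a,b)$ \emph{regular} if $p^k\nmid bc$ for all $p\le R$, and $p^2\nmid bc$ for all $p>R$. Define truncated weights by
\[
\lambda_p^*=\lambda_p\one_{p^k\nmid bc}\quad(p\le R),\qquad
\lambda_p^*=\prod_{i=1}^2w_p(Q_i)\one_{p^2\nmid d_i}\quad(p>R).
\]
Let $\nu^*$ be given by \eqref{eq:nu} with $\lambda_p^*$ in place of $\lambda_p$. By \eqref{eq:product}, $\nu$ and $\nu^*$ agree on pairs with regular invariants. The functions $\lambda_p^*$ with $p\le R$ are locally constant, so $\prod_p\lambda^*_p$ has the shape required in \eqref{eq:test}.

\begin{lemma}\label{lem:tail}
Let $\mathcal{S}$ be the set of pairs with irregular invariants. Then
\[
\limsup_{k\to\infty}\,\limsup_{X\to\infty}X^{-3}\bigl(\nu(\mathcal{S})+\nu^*(\mathcal{S})\bigr)\ll R^{-1/8}.
\]
\end{lemma}

\begin{proof}
We distinguish three ranges for the prime $p$ at which regularity fails.

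\emph{Case 1: $p>X^{1/1000}$.} If $p^2\mid bc$, then $p^2\mid b$, or $p^2\mid c$, or $p\mid\gcd(a,b)$. Counting the values of $b$ or $c$ for each $a$ gives, for any $P\ge1$,
\begin{equation}\label{eq:sieve}
\#\{(a,b):a\ll X,\ b\ll X^2,\ bc\ne0,\ p^2\mid bc\text{ for some }p>P\}\ll X^3/P+X^2 .
\end{equation}
Above each $(a,b)$ there are $O(X^\eps)$ rational orbits meeting $V(\Z)$, because by Lemma \ref{lem:good}(2) their classes are unramified outside $2bc$. Each has mass $O(1)$ for $\nu$, and mass $O(X^\eps)$ for $\nu^*$ by Lemma \ref{lem:good}(1). So this case contributes $o(X^3)$.

\emph{Case 2: $R<p\le X^{1/1000}$.} Bound $\lambda_\infty$ by a step function and the weight at $2$ by $1$. Bound the other weights of both measures by the right side of \eqref{eq:major}. This gives a function of the form \eqref{eq:test}, multiplied by $G=2^{\omega(\gcd(d_1,d_2))}\ll X^\eps$. Apply Corollary \ref{cor:indep} with $\psi=\one_{p^2\mid bc}$ and $n=p^2$. The errors, summed over $p$ and integrated in \eqref{eq:Yint}, are $o(X^3)$.

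We claim that the set where $p^2\mid bc$ has measure $O(h_p)$ in $W_{d_1}(\Z_p)\times W_{d_2}(\Z_p)$, where
\[
h_p=p^{-2}+p^{-1}\one_{p\mid b}+\one_{p^2\mid b}.
\]
This is clear if $p^2\mid b$. Suppose that $p\parallel b$, say $p\mid d_2$. The double root of $Q_2$ modulo $p$ is uniformly distributed in $\mathbb{P}^1(\F_p)$, by $\SL_2$-invariance. It is a root of $Q_1$ with probability at most $2/(p+1)$, as required. Now suppose that $p\nmid b$. Fix $Q_1$, and write $Q_2=xQ_1+Q'$ with $\langle Q_1,Q'\rangle=0$. Then
\begin{equation}\label{eq:perp}
d_2=x^2d_1+d(Q'),\qquad c=-4d_1\,d(Q').
\end{equation}
If $p\mid c$, then $x$ is a unit, determined up to sign by $Q'$. The function $d(Q')$ is a unimodular binary quadratic form in $Q'$, so it is divisible by $p^2$ on a set of measure $O(p^{-2})$. This proves the claim.

Put $h=\sum_{p>R}h_p$. By the claim, \eqref{eq:densitybound}, and $1+\kappa\le2$, the sum over $p$ of the main terms $GM_Y(d_1,d_2)$ is
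\[
\ll X\,G\,h\prod_{i=1}^2\varrho(d_i)L(1,\chi_{d_i}).
\]
The first part of Lemma \ref{lem:upper} gives $\mathbf{E}G^4\ll\sum_m15^{\omega(m)}m^{-2+\eps}\ll1$. It also gives $\mathbf{E}(h_{p_1}\cdots h_{p_j})\ll(p_1\cdots p_j)^{-2+\eps}$ for $j\le4$ distinct primes, whence $\mathbf{E}h^4\ll R^{-1/2}$. By the second part of that lemma, the main terms contribute
\[
\ll R^{-1/8}X^3\int_{Y_1,Y_2\gg1}\frac{1}{\sqrt{\log(2+Y_1)\log(2+Y_2)}}\,\frac{\dd Y_1}{Y_1}\ll R^{-1/8}X^3 .
\]

\emph{Case 3: $p\le R$.} Fix $j$. On the compact set of $(d_1,d_2)\in\Z_p^2$ with $p^j\nmid d_1d_2$, the measure of the condition $p^k\mid bc$ is a continuous function. It decreases to zero as $k\to\infty$, and it does so uniformly by Dini's theorem. Repeat the argument of Case 2 with $n=p^k$ and $h=\one_{p^j\mid b}+o_{k\to\infty}(1)$. Then let $k\to\infty$, and afterwards $j\to\infty$.
\end{proof}

\subsection{The truncated count}
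Put $\ell=\log\log X$ and $z=X^{\ell^{-1/3}}$. Let $\omega^*(c)$ be the number of primes $R<p\le z$ dividing $c$, and define
\[
\Xi(\uQ)=\frac{\omega^*(c)-\omega(d_1)-\omega(d_2)}{\sqrt{2\ell}} .
\]
Only $O(\ell^{1/3})$ primes larger than $z$ divide $c$. So by \eqref{eq:local} and the sentence following it,
\begin{equation}\label{eq:Xi}
\Xi(\uQ)=\frac{\log_2\TT(E_{a,b})}{\sqrt{2\ell}}+o(1)\qquad\text{for regular }(a,b).
\end{equation}

\begin{proposition}\label{prop:truncated}
For fixed $R$ and $k$, we have $\nu^*(\Xi\in J)=(\tau\gamma(J)V^*+o(1))X^3$, where
\[
V^*=\int_{V(\R)}\lambda_\infty\cdot V^*_f,\qquad V_f^*=\prod_p\Bigl((1-1/p)^{-1}\int_{V(\Z_p)}\lambda_p^*\Bigr).
\]
\end{proposition}

\begin{proof}
Put $\tau_\infty=(1+\kappa_\infty(Q_1))(1+\kappa_\infty(Q_2))$ in the soluble case, and $\tau_\infty=1$ in the averaged case. Then $\tau_\infty=\tau$ wherever $\lambda_\infty\ne0$. By Riemann integrability, we may replace $\lambda_\infty$ by the indicator function $\Psi$ of a box. It suffices to show that the limit is then $\gamma(J)V_f^*\int\Psi\tau_\infty$.

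Fix a small $\eta>0$. By Corollary \ref{cor:indep} and Lemma \ref{lem:upper}, the range $\min(Y_1,Y_2)<X^\eta$ contributes $O(\eta^{1/2}X^3)$ to \eqref{eq:Yint} for large $X$. From now on assume that $Y_1,Y_2\ge X^\eta$. All estimates below are uniform in this range.

\emph{Step 1: the factor $(1+\kappa)(1+\kappa)$.} We have $M_Y(d_1,d_2)\ll X(\log X)^2$. So any set of $O(X^2(\log X)^{-10})$ pairs $(d_1,d_2)$ may be discarded, at a cost of $o(X^3/\log X)$ in the sums of $M_Y$ and of $N_Y$. Discard first the pairs with $|d_i|<Y_i$ for some $i$.

In the soluble case, $\kappa_p(Q_i)=1$ wherever $\lambda_p^*\neq0$. In the averaged case, $d_i$ has bounded valuation at the primes up to $R$ and is squarefree elsewhere. So it is exactly divisible by some prime $p>R$, and the terms of $M_Y$ involving $\kappa(Q_i)$ vanish by \eqref{eq:vanish}. In both cases, $(1+\kappa(Q_1))(1+\kappa(Q_2))$ may be replaced by $\tau_\infty$, and $M_Y$ is a product of local integrals.

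The same holds if we impose a further condition $m\mid c$, where $m=X^{o(1)}$ is a product of distinct primes larger than $R$. Indeed, the prime $p$ can be chosen not to divide $m$. This condition therefore multiplies $M_Y(d_1,d_2)$ by $\prod_{p\mid m}\delta_p$. Here $\delta_p=\delta_p(d_1,d_2)$ is the probability that $p\mid c$, for the measure $\lambda_p^*\dd\mu_{d_1,p}\dd\mu_{d_2,p}$ normalized to have mass one.

\emph{Step 2: the primes dividing $b$.} Split $\prod_{p\le R}\lambda_p^*$ into residue classes, and apply Theorem \ref{thm:conics} to each $d_i$ with $D=Y_i^2$. The real densities are $Y_i$ times bounded functions of $d_i/Y_i^2$, continuous away from $0$. We obtain
\begin{equation}\label{eq:fixedY}
\sideset{}{'}\sum_{d_1,d_2}M_Y(d_1,d_2)=\Bigl(V_f^*\int\Psi\tau_\infty+o(1)\Bigr)\frac{X^3}{2\pi\sqrt{\log Y_1\log Y_2}} .
\end{equation}
Since $\log\log Y_i^2=\ell+O_\eta(1)$, the same theorem shows that $(\omega(d_1)+\omega(d_2)-\ell)/\sqrt\ell$ is asymptotically standard normal for the weights $M_Y$.

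\emph{Step 3: the primes dividing $c$.} If $p\mid b$, then $\delta_p\le2/(p+1)$, as in the proof of Lemma \ref{lem:tail}. If $p\nmid b$, reduce \eqref{eq:perp} modulo $p$. The equation $d(Q')=0$ has $2p-1$ solutions if $\chi_{d_1}(p)=1$, and one solution otherwise. Each gives $1+\chi_{d_1}(p)\chi_{d_2}(p)$ values of $x$. Hence
\[
\delta_p=\frac{(1+\chi_{d_1}(p))(1+\chi_{d_2}(p))}{p}+O(p^{-2}).
\]
Let $\chi$ be one of $\chi_{d_1}$, $\chi_{d_2}$, $\chi_{d_1}\chi_{d_2}$. Since $z=X^{o(1)}$, orthogonality shows that
\[
\sum_{(\log X)^{10}<p\le z}\frac{\chi(p)}{p}
\]
has mean square $O((\log X)^{-10})$ over all $|d_i|\ll Y_i^2$. Discard the pairs for which one of these three sums exceeds $1$ in absolute value. The primes up to $(\log X)^{10}$, together with those dividing $b$, have reciprocal sum $O(\log\ell)$. So for the remaining pairs,
\begin{equation}\label{eq:mean}
\sum_{R<p\le z}\delta_p=\ell+O(\log\ell),\qquad\sum_{R<p\le z}\delta_p^2\ll1 .
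\end{equation}

Fix $j\ge0$, and expand $(\omega^*(c)-\ell)^j$ into conditions $m\mid c$ with $m\le z^j=X^{o(1)}$. Apply Corollary \ref{cor:indep} to each. The errors, summed in absolute value over $(d_1,d_2)$, total $O(X^{3-1/50})$. By Step 1, the main term for $(d_1,d_2)$ is $M_Y(d_1,d_2)$ times the expectation of $(B-\ell)^j$, where $B$ is a sum of independent Bernoulli variables with means $\delta_p$. By \eqref{eq:mean}, the moments of $(B-\ell)/\sqrt\ell$ tend to the Gaussian moments, uniformly in $(d_1,d_2)$.

We may restrict this computation to the pairs for which the variable of Step 2 lies in a given interval. The method of moments then shows that this variable and $(\omega^*(c)-\ell)/\sqrt\ell$ are asymptotically independent standard normal variables. So the count at $Y$ with $\Xi\in J$ is given by the right side of \eqref{eq:fixedY}, with the main term multiplied by $\gamma(J)$.

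\emph{Step 4: the integral over the centre.} We have
\[
2\int_1^X\frac{1}{2\pi\sqrt{\log Y_1\log(X/Y_1)}}\,\frac{\dd Y_1}{Y_1}=\frac1\pi\int_0^1\frac{\dd u}{\sqrt{u(1-u)}}=1 .
\]
Insert the result of Step 3 into \eqref{eq:Yint}, and let $\eta\to0$.
\end{proof}

\subsection{The constant term}

\begin{lemma}\label{lem:mass}
We have $\lim_{R\to\infty}\lim_{k\to\infty}V^*=V_\FF$.
\end{lemma}

\begin{proof}
For $p>R$, we have $\int\lambda_p^*=(1-\frac1{2p}+O(p^{-2}))^2$. So these primes contribute $1+O(1/R)$ to $V^*$. For $p\le R$, we have $\int\lambda_p^*\to\int\lambda_p$ as $k\to\infty$. The integral of $\lambda_p$ is the same in the two cases, so consider the soluble case.

Let $\xi=\det(g)^{-2}\prod\dd g_{ij}$ be the invariant form on $\GL_2$. It gives $\GL_2(\Z_p)$ volume $(1-p^{-1})(1-p^{-2})$, and it is $\zeta(2)$ times our measure on $\GL_2(\R)$. The group acts on $V$ with determinant $1$. So the map $(g,a,b)\mapsto\uQ_{a,b}g$ pulls the volume form back to $\mathcal{J}\,\xi\dd a\dd b$, for a nonzero polynomial $\mathcal{J}\in\Q[a,b]$. Scaling $V$ by $t$ commutes with the action, and multiplies both the volume form and $\dd a\dd b$ by $t^6$. Hence $\mathcal{J}$ is constant.

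Above each $(a,b)$ there are $\#K_v$ soluble orbits. Each has stabilizer $E(\Q_v)[2]$, and has orbital integral $1$ when $(a,b)$ lies in $\Sigma_p$ or $\Omega$. By \eqref{eq:local},
\[
\int\lambda_p=|\mathcal{J}/2|_p\,(1-p^{-1})(1-p^{-2})\vol(\Sigma_p),\qquad
\int\lambda_\infty=|\mathcal{J}/2|_\infty\,\zeta(2)\vol(\Omega).
\]
The lemma follows from the product formula.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Combine Lemma \ref{lem:tail}, \eqref{eq:Xi}, Proposition \ref{prop:truncated} and Lemma \ref{lem:mass}. Letting $X$, then $k$, then $R$ tend to infinity gives \eqref{eq:first} and \eqref{eq:second}.

For \eqref{eq:zero} we argue as in \cite{KLO}. By \eqref{eq:sieve}, it suffices to impose the conditions $\Sigma_p$ for $p\le R$, and to replace $\log_2\TT$ by $\sum_{R<p\le z}(\one_{p\mid c}-\one_{p\mid b})$. For $(a,b)$ uniform modulo $p$, the summand has mean $0$ and variance $2/p+O(p^{-2})$. Approximate $\Omega$ by boxes, count lattice points in residue classes, and apply the method of moments.
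\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A pair $(E,C)$ is given by $A$, $B$ and an integer root $x_0$ of $x^3+Ax+B$. It is isomorphic to $(E_{a,b},\ker\phi)$ with $a=3x_0$ and $b=3x_0^2+A$. Conversely, $A=b-a^2/3$ and $B=2a^3/27-ab/3$. So $\EE_{2,\le H}=\FF(H^{1/6})$ for a large family $\FF$.

Adding \eqref{eq:first} and \eqref{eq:second} with $J=\R$ gives the first assertion. For the second, take $J=(-\infty,0]$. It remains to show that the sum of $\TT(E)$ over $\FF(X;J)$ is $o(X^3)$. This holds because $\FF(X;[-\eps,0])$ has density $O(\eps)$, while $\TT(E)\to0$ uniformly on $\FF(X;(-\infty,-\eps])$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:halves}]
As above, $\#\Sel_2(E)$ has average $6$ where $\TT(E)\le1$. It is a power of $2$, and it is at least $2\,\#\Sha(E)[2]$. If it is at most $4$ for a proportion $x$ of these curves, then $2x+8(1-x)\le6+o(1)$. This proves (1).

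For (2), we have $\#\Sel_{\hat\phi}(E')-2=2\bar S(a,b)/\TT(E)$, which is nonnegative for generic $(a,b)$. By \eqref{eq:first}, its sum over $\FF(X;[\eps,\infty))$ is $o(X^3)$. So $\Sel_{\hat\phi}(E')=\{1,b\}$ for almost all curves with $\TT(E)\ge1$. These curves have no irreducible Selmer elements, and therefore $\#\Sel_2(E)=\#\Sel_\phi(E)=2\TT(E)$.
\end{proof}

\end{document}
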